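\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ram}{Ram}

\title{A doubly exponential bound for the abundance theorem in the case $\nu=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth projective $n$-fold of numerical Kodaira dimension $0$
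has a nonzero $m$-canonical form for some $m\le 2^{2^{O(n\log n)}}$.
Known examples require $m\ge 2^{2^{n-1}}$.
The same bound holds for the index of log canonical Calabi--Yau pairs with
standard coefficients, and for the degree which defines the Iitaka fibration
of a log canonical pair with standard coefficients.
\end{abstract}

\section{Introduction}

By a theorem of Nakayama \cite{Nak}, a smooth projective variety of numerical
Kodaira dimension $0$ carries a nonzero pluricanonical form.
Kawamata \cite{Kaw} gave a short proof and extended it to log canonical pairs;
see also \cite{CKP}. We bound the degree of this form:

\begin{Thm}\label{main}
There is an absolute constant $C$ with the following property.
Let $X$ be a smooth projective variety of dimension $n$ with $K_X$
pseudo-effective. Suppose that $\dim H^0(X,mK_X+A)$ is a bounded function of
$m>0$ for every ample divisor $A$. Then $H^0(X,mK_X)\ne0$ for some $m$ with
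\[
1\le m\le 2^{(n+1)^{Cn}}.
\]
\end{Thm}

Let $m(n)$ be the best possible bound. Esser, Totaro and Wang \cite{ETW}
constructed terminal Calabi--Yau $n$-folds of index
$(s_{n-1}-1)(2s_{n-1}-3)\ge2^{2^{n-1}}$, where
$s_0,s_1,\dots=2,3,7,43,\dots$ is Sylvester's sequence; see \cite{Singh} for
smooth examples. Hence, for $n\ge2$,
\[
n-1\le\log_2\log_2m(n)\le O(n\log n).
\]
They conjecture that their examples are extremal. We do not prove this, and we
have not been able to remove the factor $\log n$.

The same bound holds for normal crossing pairs (Theorem~\ref{log}). Both results
follow from a bound for the index of Calabi--Yau pairs (Theorem~\ref{index}).
In the Addendum we remove the assumption $\nu=0$.

The abundance conjecture was recently proved by OpenAI \cite{O1}. That $m(n)$ is
finite, and more generally the index conjecture and the effective Iitaka
fibration conjecture, were proved in \cite{O3,O4} and by Hu, Liu and Shen
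\cite{HLS}. These are statements on the existence of a bound; our subject is its
size. We do not use \cite{O3,O4,HLS}. We do use the following theorem from the
preprints \cite{O1,O2}.

\medskip\noindent
(GM) {\em A projective LC pair with rational boundary and pseudo-effective log
canonical divisor has a good minimal model.} For a $\Q$-factorial DLT pair it is
reached by an MMP with scaling \cite{Bir12}.
\medskip

The proof has two main points. The first is an estimate for the canonical class
of the foliation defined by a jump in the successive minima of a divisor
(Lemma~\ref{jump}). It lets us run the induction of Hacon, McKernan and Xu
\cite{HMX} with only a polynomial loss in each dimension. The second is to bound
the denominators of moduli divisors one point at a time. Taking a common
denominator would cost a further exponential at each step.

Several ideas are borrowed. The fibration in Lemma~\ref{jump} goes back to
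\cite{EKL,HK}. Lemma~\ref{alpha} is a quantitative relative of
\cite[Proposition~4.2]{Bir19}. Lemma~\ref{stein} quantifies Birkar's bound for
Stein degrees \cite{Bir22} and follows his reduction to $\ep$-LC Fano varieties.
The determinant argument on a product in Section~\ref{sec:cyclic} comes from
\cite{O1}, and a form of it with Wronskians is in \cite{CaoP}. As far as we know,
diagonal quotients of the index one cover, and the use of product decompositions
and a fixed point formula for denominators, are also ingredients of \cite{O3};
we claim no novelty for them.

The base field is $\C$ unless another is named, and divisors have rational
coefficients. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. The
{\em standard} coefficients are $1$ and $1-1/l$ for positive integers $l$. A pair
is $\ep$-LC if its log discrepancies are at least $\ep$. The constants implied by
$O(\ )$ are absolute.

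\section{Successive minima and fibrations}

A {\em fibration} of a normal projective $n$-fold $X$ is a dominant rational map
whose general fiber is irreducible of dimension $d$, with $0<d<n$. We denote by
$W$ the closure of a very general fiber, by $\cF\subset T_X$ the saturated
subsheaf tangent to the fibers, and put $K_{\cF}=-c_1(\cF)$.

Let $A$ be nef and big, and let $x\in X$ be very general. Let
$\mathbf{B}_t(x)$ be the common zero locus of the sections
$\sigma\in H^0(X,mA)$ with $\ord_x\sigma>tm$, for all sufficiently divisible $m$.
The {\em successive minima} of Ambro and Ito \cite{AI} are
\[
\ep_i=\ep_i(A)=\min\{t\ge0\mid \operatorname{codim}_x\mathbf{B}_t(x)<i\},
\qquad \ep_1\ge\dots\ge\ep_n>0.
\]
The first is the supremum of the multiplicities at $x$ of effective divisors
$\Q$-linearly equivalent to $A$. The last is the Seshadri constant at $x$. Thus
$\ep_n^n\le A^n\le\ep_1^n$, and $A^e\cdot Z\ge\ep_n^e$ for every $e$-dimensional
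subvariety $Z$ through $x$. We put $\gamma_n=2^{8n}$.

\begin{Lem}\label{jump}
Let $X$ be $\Q$-factorial, and let $N$ be a pseudo-effective divisor such that
$c_1(\cE)\preceq N$ for every subsheaf $\cE$ of the reflexive cotangent sheaf
$\Omega_X$. Suppose that $\ep_k\ge\gamma_n\ep_{k+1}$, where $0<k<n$. Then the
sections of the multiples of $A$ determine a fibration with $d=n-k$ such that
\[
A^d\cdot W\le(\gamma_n\ep_{k+1})^d,\qquad
K_{\cF}\preceq K_X+\gamma_n(N+A/\ep_k).
\]
\end{Lem}

\begin{proof}
Put $u=\ep_{k+1}$ and $s=\ep_k/2$. Let $W$ be a $d$-dimensional component of
$\mathbf{B}_u(x)$ through $x$, and put $w=A^d\cdot W$. Since $x$ is very general,
a section $\sigma$ of $mA$ extends to a family $\sigma_{x'}$ with
$\ord_{x'}\sigma_{x'}\ge\ord_x\sigma$. Differentiation in $x'$ shows that the
leading forms at $x$ of the sections of $mA$ are stable under partial
derivatives. Moreover the derivatives in $x'$ of order less than
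$\ord_x\sigma-um$ vanish on the family of the $W$'s, which dominates $X$.
As in \cite[\S2]{EKL}, it follows that
\begin{equation}\label{diff}
\ord_W\sigma\ge\ord_x\sigma-um.
\end{equation}

Hence $\mathbf{B}_u(y)\subset\mathbf{B}_{2u}(x)$ for very general $y\in W$.
As $y$ moves in $W$, a $d$-dimensional component of $\mathbf{B}_u(y)$ through $y$
sweeps out a subvariety of $\mathbf{B}_{2u}(x)$ containing $W$. Since $2u<\ep_k$,
this subvariety is $W$. So $W$ is the only such component at $y$, and the $W$'s
are the fibers of a fibration.

The sections with $\ord_x\sigma>sm$ have $W$ as a component of their base locus
for divisible $m$, and vanish to order at least $sm/2$ along it. Let $P$ be their
moving part on a resolution. Intersecting $k$ general members, we get
\[
P^n\le P^k\cdot(mA)^d\le m^n\bigl(A^n-(s/2)^kw\bigr).
\]
The volume of this graded series is the limit of $P^n/m^n$. Therefore the image
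$\mathcal{Q}$ of $H^0(X,mA)\otimes\cO$ in the sheaf of $\lfloor sm\rfloor$-jets of
$mA$ on the smooth locus satisfies
\begin{equation}\label{rank}
\operatorname{rank}\mathcal{Q}\ge(1-o(1))(s/2)^kw\,m^n/n!.
\end{equation}

Fix a movable curve class $\alpha$. Let $\cN\subset\Omega_X$ be the saturated
conormal sheaf of the fibration. Refine $\cN\subset\Omega_X$ by the
Harder--Narasimhan filtrations of $\cN$ and $\Omega_X/\cN$ with respect to
$\alpha$. Choose coordinates $z_1,\dots,z_n$ at a very general point $x$ whose
differentials are adapted to this filtration, with $W=\{z_1=\dots=z_k=0\}$.
Let $\mu_i$ be the slope of the graded piece to which $dz_i$ belongs.
Choose a monomial order refining the induced filtration of the symmetric algebra.
Let $\Gamma$ be the set of exponents $e$ with $|e|\le sm$ of the leading monomials
of the leading forms of sections of $mA$. Then
$\#\Gamma=\operatorname{rank}\mathcal{Q}$.

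Write $e=(e',e'')\in\Z^k\times\Z^d$. By (\ref{diff}) we have $|e''|\le um$.
Comparison with (\ref{rank}) gives $w\le2^k\binom nk u^d$, which implies the first
assertion. If $e\in\Gamma$, then $(0,e'')\in\Gamma$ by differentiation. Sections
with distinct exponents of this form are independent on $W$. So at most
$(1+o(1))wm^d/d!$ values of $e''$ occur. By (\ref{rank}), for $i\le k$ the
proportion of $e\in\Gamma$ with $e_i<\theta sm$ is at most $\theta n4^n+o(1)$.
Let $\bar e_i$ be the mean of $e_i/m$ over $\Gamma$, and put
$\theta_0=1/(6n4^n)$. For large $m$ we obtain
\[
\theta_0s\le\bar e_i\le s\quad(i\le k),\qquad 0\le\bar e_i\le u\quad(i>k).
\]

The sheaf $\mathcal{Q}$ is globally generated, so its degree is nonnegative.
Its graded pieces are subsheaves of $\cO(mA)$ tensored with products of symmetric
powers of the graded pieces of $\Omega_X$. These products are semistable
\cite{GKP}. Hence $0\le A\cdot\alpha+\sum\bar e_i\mu_i$.

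Let $-Q$ be the sum of the negative $\mu_i$ with $i\le k$. By assumption, the sum
of the positive $\mu_i$ with $i\le k$ is at most $N\cdot\alpha$, and that with
$i>k$ is at most $N\cdot\alpha+Q$. Thus
\[
0\le A\cdot\alpha+sN\cdot\alpha-\theta_0sQ+u(N\cdot\alpha+Q).
\]
Since $4/\theta_0\le\gamma_n$ and $u\le\theta_0s/2$, we conclude that
\[
(K_{\cF}-K_X)\cdot\alpha=-c_1(\cN)\cdot\alpha\le Q
\le\gamma_n(N+A/\ep_k)\cdot\alpha.
\]
The second assertion follows from the duality between the movable cone of curves
and the pseudo-effective cone \cite{BDPP}.
\end{proof}

A {\em g-pair} $(X,B+M)$ is a projective generalized pair in the sense of
\cite{BZ}: $B\ge0$, $M$ is a b-divisor which descends to a nef divisor on some
model, and $K_X+B+M$ is $\Q$-Cartier. We use the letter $M$ also for its traces.
The terms LC and KLT refer to generalized discrepancies. A g-pair is
{\em log smooth} if $X$ is smooth, $M$ descends to $X$, and $B$ has simple normal
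crossing support and coefficients at most $1$.

Campana and P\u aun \cite{CP} proved that the quotients of the orbifold cotangent
bundle of a log smooth pair with pseudo-effective log canonical divisor have
pseudo-effective determinants. Add a small ample divisor to $M$ and replace the sum
by a general boundary. In the limit we obtain, for a log smooth g-pair with
$K_X+B+M$ pseudo-effective,
\begin{equation}\label{CP}
c_1(\cE)\preceq K_X+B+M\quad\text{for all }\cE\subset\Omega_X.
\end{equation}

\begin{Lem}\label{WP}
Let $X$ be $\Q$-factorial with a fibration. Let $(X',B+M)$ be a log smooth g-pair
with a birational morphism $\pi:X'\to X$, such that the fibration is a morphism
$X'\to T$ with very general fiber $W'$. If $L$ is nef and
$K_{\cF}+\pi_*(B+M)\preceq L$, then
\[
\vol\bigl((K_{X'}+B+M)|_{W'}\bigr)\le L^d\cdot W.
\]
\end{Lem}

\begin{proof}
After small ample perturbations of $M$ and $L$, we may absorb $M$ into $B$ and
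assume that $G=L-K_{\cF}-\pi_*B$ is big. By flattening, we may assume that every
vertical prime divisor of $X$ dominates a divisor of $T$; new exceptional divisors
are added to $B$ with coefficient $1$. Take a generically finite base change
$T'\to T$, with $T'$ smooth, which makes these divisors reduced components of the
fibers. Resolving the main component, we get $f:V\to T'$ and a generically finite
morphism $g:V\to X$. We may assume that the horizontal part $\Delta$ of the
pull-back of $B$ has simple normal crossing support. Outside the $g$-exceptional
divisors we have $K_{V/T'}=g^*K_{\cF}$ and $\Delta\le g^*\pi_*B$.

For divisible $k$, the sheaf $f_*\cO(k(K_{V/T'}+\Delta))$ is weakly positive
\cite[Theorem~4.13]{Cam}. Let $H$ be ample on $T'$, and choose $\eta>0$ with
$g^*G-\eta f^*H$ big. For divisible $j$, products of $j$ sections of
$k(K_{W'}+B|_{W'})$ extend to sections of $jk(K_{V/T'}+\Delta+\eta f^*H)$ with
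poles only on $g$-exceptional divisors. After multiplication by a fixed section,
they become sections of $jk\,g^*L$ with such poles, hence regular sections.
Restrict them to $W'$. We find that the subalgebra generated in degree $k$ has
volume at most $L^d\cdot W$. Now let $k\to\infty$.
\end{proof}

\section{Seshadri constants}

Let $b_P$ and $m_P$ denote the coefficients of $B$ and $M$ at a prime divisor $P$.
We say that a g-pair has {\em level $p$} if all $b_P\le1$ and:
\begin{itemize}
\item[(a)] every coefficient of $M$, on every model, has denominator at most $p$;
\item[(b)] there is an integer $1\le b\le p$ such that, for every prime divisor $P$
on $X$, the denominator $l_P$ of $b(b_P+m_P)$ satisfies $l_P(1-b_P)\le1$.
\end{itemize}
Pairs with standard coefficients have level $1$. In (b) we have $l_P=1$ whenever
$b_P<1/2$. By considering weighted blow-ups, we see that (a) is equivalent to the
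following: on some model to which $M$ descends, its Cartier index at each point is
at most $p$. The global Cartier index may be much larger.

A log smooth g-pair with $N=K_X+B+M$ big is of {\em type $p$} if it has level $p$,
or if it satisfies
\begin{equation}\tag{$*_p$}
b_P\le1-1/p\text{ for all }P,\qquad pN\text{ is integral},\qquad B+M\preceq pN.
\end{equation}
Both conditions pass to very general fibers of morphisms. They also pass to higher
log resolutions, without changing the push-forward of $B$. For the first, give the
exceptional divisors coefficient $1$. For the second, take the crepant boundary and
raise its negative coefficients into $[0,1/p)$ by multiples of $1/p$.

In this section $X$ is a $\Q$-factorial projective $n$-fold, and $v\le1$ is a
positive lower bound for $\vol(N)$ for all g-pairs of type $p$ and dimension
less than $n$.

\begin{Lem}\label{section}
Let $A$ be nef and big. Suppose that $(X,G)$ is KLT for every effective
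$G\sim_\Q A$, and put $I=n^n/A^n$.

(1) The Cartier index of an integral divisor at any point is at most $I$.

(2) Let $L$ be a nef and big integral divisor, and $(X,\Delta)$ a KLT pair with
$L-(K_X+\Delta)$ nef. Then $|jL|\ne\emptyset$ for some $1\le j\le2+(n+1)I^2$.
\end{Lem}

\begin{proof}
(1) Let $\xi$ be a valuation centered at a closed point, with log discrepancy
$a(\xi)$. If $a(\xi)^n\vol(\xi)<A^n$, a dimension count gives $G$ with
$\xi(G)>a(\xi)$, which is impossible. So the normalized volume of each point is at
least $A^n$. By \cite[Corollary~1.4]{XZ}, the local index is at most $n^n$ divided
by the normalized volume.

(2) Let $\mathcal{R}=\bigoplus_{j\in\Z}\cO_X(jL)$, and let $\mathcal{M}$ be a
finitely generated graded $\mathcal{R}$-module with irreducible support in $X$.
If $i$ is the index of $L$ at the generic point of the support, then $\mathcal{M}$
and its shift by $i$ are isomorphic there. So their classes in the Grothendieck
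group differ by modules with smaller support. By induction on the support, the
sequence $\chi(X,\cO_X(jL))$ is annihilated by $\prod_{i\le I}(\tau^i-1)^{n+1}$,
where $\tau$ is the shift. This recurrence has length at most $(n+1)I^2$.
For $j\ge2$ we have $\chi=h^0$ by the vanishing theorem, and $h^0$ is not
eventually zero.
\end{proof}

\begin{Lem}\label{alpha}
Let $X$ be $\ep$-LC, and let $A$ be a nef integral divisor such that $|A|$ is
birational and $K_X\preceq A$. Put $R=(3n+5)^nA^n$ and $\eta=\ep v/(5R^2)$.
If $G\ge0$, $G\preceq\eta A$ and $K_X+G$ is nef, then $(X,G)$ is KLT.
\end{Lem}

\begin{proof}
A general subsystem of $|A|$ gives a generically finite morphism
$\phi:X'\to\PP^n$ from a resolution of $X$. Put $H=\phi^*\cO(1)$. Let $\Sigma$ be
the reduced divisor formed by the exceptional divisors over $X$, the ramification
divisor $\Ram\sim K_{X'}+(n+1)H$, and $2n+1$ general members of $|H|$. We may
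assume that it has simple normal crossings.

Let $(U,\Sigma_U)$ be the log canonical model of $(X',\Sigma)$, and put
$N=K_U+\Sigma_U$. Since extremal rays have length at most $2n$, $\phi$ is a
morphism on $U$ and $N-H$ is nef. The push-forward of $K_{X'}+\Sigma$ to $X$ is
$\preceq(3n+4)A$. So $(A+N)^n\le R$ on a common resolution, and both $N^n$ and
$A\cdot N^{n-1}$ are at most $R$.

By adjunction, each component $E$ of $\Sigma_U$ satisfies $N^{n-1}\cdot E\ge v$.
Since $\Ram_U\preceq N$, the coefficients of $\Ram_U$ are at most $R/v$.
Let $K_U+\Lambda$ and $G_U$ be obtained from $K_X$ and $G$ by pulling back to a
common resolution and pushing forward. Then $\Lambda\le(1-\ep)\Sigma_U$, the
coefficients of $G_U$ along $\Sigma_U$ are at most $\eta R/v$, and
$\deg\phi_*G_U\le\eta R$. Put $t=\ep v/(4R)$ and
\[
\Gamma=(1-t)\Sigma_U-t\Ram_U+\phi^*\phi_*G_U.
\]
Then $K_U+\Gamma=(1-t)N+t\phi^*(K_{\PP^n}+t^{-1}\phi_*G_U)$. Since
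$\deg t^{-1}\phi_*G_U<1$, the sub-pair $(U,\Gamma)$ is KLT. Along $\Sigma_U$ the
coefficients of $\Gamma$ are at least $1-\ep/2$, and divisors outside $\Sigma_U$
are not contracted by $\phi$. Hence $\Gamma\ge\Lambda+G_U$. As $K_X+G$ is nef, the
negativity lemma shows that its pull-back is at most that of $K_U+\Gamma$.
\end{proof}

We shall use a standard consequence of the Nadel vanishing theorem
(cf.\ \cite{EKL}). If $L$ is a nef and big integral divisor with $K_X\preceq L$,
then
\begin{equation}\label{bir}
|mL|\text{ is birational whenever }(m-1)\ep_n(L)>2n.
\end{equation}

\begin{Prop}\label{sesh}
Let $X$ be $\ep$-LC, and let $(X',B+M)$ be of type $p$ with a birational morphism
$\pi:X'\to X$. Let $L$ be a nef and big integral divisor with
$\pi_*(K_{X'}+B+M)\preceq L$. Suppose that there is $\Delta\ge0$ such that
$\Delta\preceq L$, and both $K_X+\Delta$ and $L-(K_X+\Delta)$ are nef. Then
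\[
\ep_n(L)\ge(\ep v/2)^{(n+1)^{O(1)}}.
\]
\end{Prop}

\begin{proof}
By (\ref{CP}), Lemma~\ref{jump} applies with $A=N=L$. If
$\ep_k\ge\gamma_n\ep_{k+1}$, it gives a fibration with
$K_{\cF}+\pi_*(B+M)\preceq3\gamma_nL/\min(1,\ep_k)$. Lemma~\ref{WP} then yields
$v\le(3\gamma_n^2\ep_{k+1}/\min(1,\ep_k))^d$. So in any case
$\ep_{k+1}\ge\min(1,\ep_k)\,v/(3\gamma_n^2)$, and
\[
\ep_n\ge\min(1,\ep_1)/\beta,\qquad\beta=(3\gamma_n^2/v)^n.
\]

We may therefore assume that $\ep_1\le1$. Put $m=\lfloor2n/\ep_n\rfloor+2$ and
$A=mL$. Then $|A|$ is birational by (\ref{bir}), and $1\le A^n\le(4n\beta)^n$.
Let $\eta$ be as in Lemma~\ref{alpha}. We have to bound $m$, so we may assume
that $\eta m\ge2$. Then $(X,\Delta+G)$ is KLT for every effective $G\sim_\Q tA$
with $0\le t\le\eta/2$. Lemma~\ref{section}, applied to $\eta A/2$, gives a member
$G$ of $|jL|$ with $j\le2+(n+1)(2n/\eta)^{2n}$. Since $G$ is a nonzero integral
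divisor, $(X,\Delta+G)$ is not KLT. Hence $m<2j/\eta$.
\end{proof}

\section{Gaps for generalized pairs}

We recall two standard operations \cite{BCHM}, \cite[\S4]{BZ}. Let $Y$ be
$\Q$-factorial and KLT, and let $(Y,\Delta+M)$ be an LC g-pair.

\begin{itemize}
\item[(M)] Suppose that $K_Y+\Delta+M\equiv0$ and that a divisor $E$ over $Y$ has
log discrepancy less than $1$. Extract $E$ if it is exceptional, and run a
$(-E)$-MMP. The result is a crepant model on a $\Q$-factorial KLT Mori fiber
space, on which $E$ is relatively ample.
\item[(T)] If the g-pair is not KLT, then an arbitrarily small perturbation of the
class of $\Delta+M$ gives an LC pair with exactly one LC place. This place is an LC
place of the original g-pair.
\end{itemize}

\begin{Lem}\label{arith}
Let $x=k-\sum_{i=1}^4a_i/l_i>0$, where $k,a_i,l_i,q$ are integers with
$0\le a_i\le q$ and $l_i,q\ge1$. Then $x\ge(8q)^{-16}$.
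\end{Lem}

\begin{proof}
Assume that $l_1\le\dots\le l_4$, and put $P_j=l_1\cdots l_j$. Let $j\ge0$ be the
first index with $l_{j+1}>8qP_j$, or $j=4$ if there is none. Then
$P_j\le(8q)^{15}$. We have $k-\sum_{i\le j}a_i/l_i\ge1/P_j$, and the remaining
terms add up to at most $1/(2P_j)$.
\end{proof}

\begin{Lem}\label{adj}
Let $(Y,B+M)$ have level $p$, with $Y$ $\Q$-factorial and KLT. Let $S$ be a
component of $\lfloor B\rfloor$ such that $(Y,S+t(B-S+M))$ is LC for some
$t\ge1-(2p)^{-100}$. Then adjunction gives a g-pair $(S^\nu,B_S+M_S)$ of level
$p^2$ on the normalization of $S$.
\end{Lem}

\begin{proof}
Subtract $m_S\operatorname{div}(h)$ from $M$, where $\ord_Sh=1$, and multiply $b$
by the denominator of $m_S$. Now $b\le p^2$, condition (b) is preserved, and the
local indices of $M$ along the strict transform of $S$ are still at most $p$.
So the restriction $M_S$ satisfies (a).

Let $Q$ be a prime divisor on $S^\nu$. If $(Y,S)$ is not PLT there, then the
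assumption forces $b_Q=1$. Otherwise $Y$ has a cyclic quotient singularity of some
order $l$ there. Each prime divisor $P_i\ne S$ through $Q$ restricts with
coefficient $k_i/l$, where $k_i$ is a positive integer. We have
\[
1-b_Q=\frac{1-u}l,\qquad u=\sum k_i(b_i+m_i)-lm_Q\ge\sum k_ib_i,\qquad tu\le1.
\]
In particular $\sum k_i\le2$, where the sum is over the $i$ with $b_i\ge1/2$.
Let $q\le p^5$ be a multiple of $b$ which clears the denominators of $m_Q$ and of
these $m_i$. By (b), $q(u-1)$ has the form in Lemma~\ref{arith}. So $u>1$ would
imply $u-1\ge(2p)^{-85}$, contrary to $tu\le1$. Thus $b_Q\le1$.

If $b_Q<1$, then at most one $P_i$, say $P_1$, has $l_i>1$; put $l_1=1$ if there is
none. Since $l(b_Q+m_Q)=l-1+\sum k_i(b_i+m_i)$, the denominator of $b(b_Q+m_Q)$
divides $ll_1$. On the other hand $1-b_Q\le1/(ll_1)$.
\end{proof}

\begin{Thm}\label{gap}
There is an absolute constant $C_0$ such that
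$\delta=\delta(n,p)=(2p)^{-(n+1)^{C_0n}}$ has the following properties. Let
$(X,B+M)$ be a g-pair of level $p$ and dimension at most $n$, and put $N=K_X+B+M$.

(1) If $X$ is $\Q$-factorial and KLT, and $(X,(1-\delta)(B+M))$ is LC, then
$(X,B+M)$ is LC.

(2) If $(X,B+M)$ is LC and $N$ is big, then $K_X+(1-\delta)(B+M)$ is big.

(3) Under the assumptions of (2), $\vol(N)\ge\delta$, and
$|\lfloor mN\rfloor|$ is birational for some positive multiple $m\le1/\delta$ of
$b$.

(4) Every g-pair of type $p$ and dimension at most $n$ has volume at least
$\delta$.
\end{Thm}

\begin{proof}
We use induction on $n$, with $C_0\ge7$. Put $\delta_0=\delta(n-1,p^2)$ if $n\ge2$,
and $\delta_0=(2p)^{-100}$ if $n=1$. Call a positive number {\em controlled} if it
and its inverse are at most $\delta_0^{-(n+1)^{O(1)}}$, with an implied constant
independent of $C_0$. It suffices to prove each assertion with a controlled
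$\delta$.

Let $n=1$. Then (1) is trivial. In (2) we may assume that $X=\PP^1$ and
$\deg(B+M)<5/2$. At most four points have $b_P\ge1/2$. As in Lemma~\ref{adj}, we
get $\deg N\ge(2p)^{-85}$ from Lemma~\ref{arith}. So we assume that $n\ge2$ in the
proofs of (1) and (2).

\medskip
(1) Suppose that the LC threshold $t$ of $B+M$ lies in $[1-\delta_0,1)$. By (T) we
can extract an LC place $S$ of $(X,t(B+M))$ by an extremal morphism $\pi:Y\to X$
such that $(Y,S)$ is $\Q$-factorial and PLT. Then $K_Y+S+B_Y+M$ is $\pi$-ample,
where $B_Y$ is the strict transform. Let $F$ be a small $\Q$-factorialization of a
general fiber of $S\to\pi(S)$. Lemma~\ref{adj} gives a g-pair $(F,B_F+M_F)$ of
level $p^2$ with $K_F+B_F+M_F$ big. The g-pair with boundary
$(1-t)\Diff(0)+t(B_F+M_F)$ on $F$ is LC with numerically trivial log canonical
divisor. By induction, $(F,B_F+M_F)$ is LC and then $K_F+t(B_F+M_F)$ is big.
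This is a contradiction. So (1) holds with $\delta_0$.

\medskip
(2) We may assume that the g-pair is log smooth. Extend $B$ to all birational
models by giving coefficient $1$ to the divisors exceptional over $X$. On every
model the level is $p$ and $N$ is big. For $\sigma\le\delta_0$, a
{\em $\sigma$-model} is a $\Q$-factorial KLT model $Y$ with an LC g-pair
$(Y,\Delta+tM)$ such that
\[
K_Y+\Delta+tM\equiv0,\qquad\Delta\ge(1-\sigma)B,\qquad1-\sigma\le t\le1.
\]

{\em Step 1.} If a model $Y$ is a Mori fiber space over a base of positive
dimension, then $K_Y+(1-\sigma)(B+M)$ is big on the general fiber. This follows by
induction, applied on a resolution. So a Mori fiber space which is a $\sigma$-model
has Picard number $1$.

Suppose that $E$ has log discrepancy at most $\sigma$ on a $\sigma$-model. By (M)
we may assume that $E$ is a divisor on $Y$ and $\rho(Y)=1$. Let $B^E$ be obtained
from $B$ by raising the coefficient of $E$ to $1$. Then $\Delta\ge(1-\sigma)B^E$,
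so $(Y,B^E+M)$ is LC by (1). The divisor $N^E=K_Y+B^E+M$ is ample.
By Lemma~\ref{adj} and induction,
\begin{equation}\label{onE}
(N^E)^{n-1}\cdot E\ge\delta_0,\qquad
\bigl(K_Y+E+(1-\sigma)(B^E-E+M)\bigr)|_{E}\text{ is big}.
\end{equation}

{\em Step 2.} If $E$ is an LC place, the second divisor in (\ref{onE}) is anti-nef,
a contradiction. So all $\delta_0$-models are KLT. It follows that, on a
$\delta_0/2$-model, $(Y,G)$ is KLT for every effective $G\equiv-(\delta_0/2)K_Y$.
Otherwise $(1-s\delta_0/2)(\Delta+tM)+sG$ would give a non-KLT $\delta_0$-model for
some $s\in(0,1]$. In particular $\vol(-K_Y)\le(2n/\delta_0)^n$.

{\em Step 3.} Put $\ep=(\delta_0/4n)^{n+2}$. Then every $\ep$-model is $\ep$-LC.
Otherwise we are in the situation of Step 1 with $\sigma=\ep$. There
$E\preceq B^E+M\preceq-2K_Y$ and $N^E\preceq-2\ep K_Y$. So (\ref{onE}) gives
$\delta_0\le2^n\ep(2n/\delta_0)^n$, which is false.

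{\em Step 4.} Suppose that $\sigma\le\ep/2$ and $K_X+(1-\sigma/2)(B+M)$ is not big.
Then $K_X+(1-\sigma)(B+M)$ is not pseudo-effective. Its MMP ends with a Fano variety
$Y$ with $\rho(Y)=1$, by Step 1. Adding a general ample divisor, we make $Y$ a
$\sigma$-model. On $Y$, the divisor $N$ is ample and $N\preceq-2\sigma K_Y$.

The sum of the coefficients of $\Delta$ is at most $n+1$ \cite[18.24]{FA}. So at
most $4n+4$ prime divisors have $b_P\ge1/2$. By Step 3 they satisfy
$1-b_P\ge\ep/2$, hence $l_P\le2/\ep$. Therefore $qN$ is integral for a controlled
integer $q$.

Proposition~\ref{sesh}, with $L=-K_Y$ and a boundary $\Q$-linearly equivalent to
$L$, shows that $(-K_Y)^n$ is controlled. Lemma~\ref{section}, with
$A=-(\delta_0/2)K_Y$, now gives a member of $|jqN|$ with $j$ controlled.
This member is not a KLT boundary, so $2\sigma jq>\delta_0/2$ by Step 2.
Thus $\sigma$ is bounded below by a controlled number. This proves (2) with a
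controlled constant $\delta_2$.

\medskip
(3) and (4). We may assume that $(X,B+M)$ is of type $p$. If it satisfies $(*_p)$,
put $B'=B$ and $q=p$. If it has level $p$, let $q\ge8/\delta_2$ be a controlled
multiple of $b$. Obtain $B'$ from $B$ by lowering each coefficient $b_P\ge1/2$ by an
amount in $[1/q,2/q)$, so that $q(B'+M)$ is integral. Then
$B'\ge(1-\delta_2/2)B$. In both cases $(X,B'+M)$ satisfies $(*_q)$, and
$N'=K_X+B'+M$ satisfies $N\preceq2N'$; in the second case this follows from (2).

Let $Y$ be a minimal model of $(X,B'+M)$. It is $\Q$-factorial and $1/q$-LC.
Apply Proposition~\ref{sesh} to $Y$, to the original g-pair of type $p$ on a common
resolution, to $L=2qN'_Y$, and to an effective
$\Delta\sim_\Q B'_Y+M+N'_Y$. We get a controlled lower bound for $\ep_n(L)$.
Since $N'\le N$, the assertions follow from $L^n\ge\ep_n(L)^n$ and (\ref{bir}).
\end{proof}

\begin{Cor}\label{CY}
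(1) An $\ep$-LC Fano $n$-fold $Y$ satisfies
$(-K_Y)^n\ge\delta(n,\lceil4/\ep\rceil)$.

In the following, let $Y$ be a $\Q$-factorial KLT $n$-fold, $(Y,B+M)$ an LC g-pair
of level $p$ with $N=K_Y+B+M\equiv0$, and $\delta=\delta(n,p)$.

(2) Let $(Y,\Delta+tM)$ be LC with $K_Y+\Delta+tM\equiv0$,
$\Delta\ge(1-\delta)B$ and $1-\delta\le t\le1$. Then a divisor with log discrepancy
at most $\delta$ for this g-pair is an LC place of $(Y,B+M)$.

(3) If $(Y,B+M)$ is KLT and $Y$ is Fano with $\rho(Y)=1$, then $rN$ is principal for
some positive multiple $r\le(2p)^{(n+1)^{O(n)}}$ of $b$.
\end{Cor}

\begin{proof}
(1) On a log resolution, let $M$ be the pull-back of $-2K_Y$. Give the exceptional
divisors coefficients in $[1-\ep/2,1-\ep/4]$ so that $p(K+B+M)$ is integral, where
$p=\lceil4/\ep\rceil$. This g-pair satisfies $(*_p)$ and has volume $(-K_Y)^n$.

(2) Apply (M) to the divisor $E$, and let $B^E$ be as above. The g-pair with
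boundary $B^E+M$ is LC by Theorem~\ref{gap}(1). Its log canonical divisor is
numerically $aE$, where $a$ is the log discrepancy of $E$ for $(Y,B+M)$. If $a>0$,
this contradicts Theorem~\ref{gap}(2) on a general fiber.

(3) By (2) the g-pair is $\delta$-LC. As in Step 4, $qN$ is integral for a multiple
$q\le p\delta^{-2n-2}$ of $b$. It is a torsion class since $Y$ is Fano. Let $r'$ be
its order, and $Y'$ a small $\Q$-factorialization of the associated cyclic cover.
This cover is \'etale in codimension $1$, so the pull-back of our g-pair is KLT of
level $p$. By (2) and the argument of Step 2,
$r'(-K_Y)^n=\vol(-K_{Y'})\le(n/\delta)^n$. We conclude by (1).
\end{proof}

\begin{Lem}\label{stein}
Let $(X,B)$ be a geometrically integral projective LC pair of dimension at most $n$
over a field $k$ of characteristic $0$. Suppose that $K_X+B\equiv0$ and that the
pair is not KLT. Then it has an LC place with at most $S_n=2^{(n+1)^{O(n)}}$
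geometric components.
\end{Lem}

\begin{proof}
Take a DLT model and apply (M) over $k$ to a component $S$ of $\lfloor B\rfloor$.
If the base has positive dimension, we apply induction to the generic fiber. So let
$X$ be a KLT Fano variety of Picard number $1$ over $k$. It suffices to find a
suitable LC place of $(X,S)$.

If $(X,\Delta)$ is LC but not KLT and $-(K_X+\Delta)$ is ample, then it has a
geometrically irreducible LC place. This follows from (T) and the connectedness
theorem \cite[17.4]{FA}. So we may assume that $K_X+S\equiv0$.

Put $\delta=\delta(n,1)$. Extract all divisors whose log discrepancy for $X$ is less
than $\delta$. They are LC places of $(X,S)$ by Corollary~\ref{CY}(2), applied on a
small $\Q$-factorialization over $\bar k$. Then run a $K$-MMP. Using induction again
if the base has positive dimension, we reduce to the case where $X$ is a
$\delta$-LC Fano variety, $S$ is reduced and $K_X+S\equiv0$.

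Suppose that $(X,G)$ is not KLT for some effective $G\equiv-(\delta/2)K_X$ defined
over $k$. For some $c\le1$, the pair $(X,(1-\delta)S+cG)$ is LC and not KLT, so it
has a geometrically irreducible LC place. Adding a general ample divisor, we see
from Corollary~\ref{CY}(2) that this is an LC place of $(X,S)$.

Suppose that there is no such $G$. If the stability threshold of $X_{\bar k}$ is
less than $1$, it is an infimum over divisors defined over $k$
\cite[Theorem~1.2]{Zh}. Hence it is at least $\delta/2$. The global LC threshold of
$X_{\bar k}$ is then at least $\delta/(2n+2)$ \cite[Theorem~A]{BJ}. It follows that
$(-K_X)^n\le2^{(n+1)^{O(n)}}$. By Corollary~\ref{CY}(1) and Lemma~\ref{section}(1),
the local indices on a small $\Q$-factorialization of $X_{\bar k}$ are at most some
integer $I\le2^{(n+1)^{O(n)}}$. So the g-pair with $B=S$ and $M=-K_X$ has level $I$.
By Lemma~\ref{adj} and Theorem~\ref{gap}(3), each geometric component $S'$ of $S$
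satisfies $(-K_X)^{n-1}\cdot S'\ge\delta(n,I^2)$. The sum of these numbers is
$(-K_X)^n$, and the number of components is bounded as required.
\end{proof}

\section{Cyclic quotients without fibrations}\label{sec:cyclic}

A finite cover is {\em quasi-\'etale} if it is \'etale in codimension $1$.

\begin{Prop}\label{prim}
Let $Y$ be a terminal projective $n$-fold with $K_Y\sim0$ and $H^1(Y,\cO_Y)=0$.
Let $Y\to X=Y/G$ be a quasi-\'etale quotient by a cyclic group of order $r$.
Suppose that $X$ is $\Q$-factorial and that every divisor of positive Iitaka
dimension on $X$ is big. Then $r\le2^{(n+1)^{O(n)}}$.
\end{Prop}

\begin{proof}
Note that $n\ge2$. Choose an ample divisor $A$ on $X$ with $1/2\le\ep_1(A)\le1$, and
let $A_Y$ be its pull-back. Let $V=(Y\times Y)/G$ be the quotient by the diagonal
action. It is a cyclic quasi-\'etale cover of $X\times X$ of degree $r$. Put
$A_V=A_1+A_2$, where $A_i=p_i^*A$. By (\ref{CP}) on resolutions of $Y$ and
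$Y\times Y$, Lemma~\ref{jump} applies with $N=0$ to $X$ and to small
$\Q$-factorializations of $Y$ and $V$. Put $\delta=\delta(n,1)$ and
$\beta=(\gamma_n^2/\delta)^n$.

\medskip
{\em Step 1.} We claim that a fibration of $X$ with $K_{\cF}\preceq\lambda A$,
$\lambda>0$, satisfies
\begin{equation}\label{fiber}
\lambda^dA^d\cdot W\ge\delta.
\end{equation}
Let $Y'$ be a $G$-equivariant resolution of $Y$ on which the fibration is a
morphism, and $W'$ a component of a very general fiber. The transform on $X$ of an
ample divisor of the base is big by assumption. Its pull-back to $Y'$ is the sum of
a vertical divisor and a divisor exceptional over $Y$. Since $Y$ is terminal, $W'$
is of general type. The map $W'\to W$ is generically Galois, of degree $h$ say.
Theorem~\ref{gap}(3) for the quotient pair gives $\vol(K_{W'})\ge h\delta$.
Lemma~\ref{WP} gives $\vol(K_{W'})\le h\lambda^dA^d\cdot W$. This proves
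(\ref{fiber}).

A fibration of $Y$ given by Lemma~\ref{jump} is $G$-invariant and descends to $X$.
So Lemma~\ref{jump} and (\ref{fiber}) show that $\ep_1\le\beta\ep_n$ both for $A$
and for $A_Y$. Comparing volumes, we get
\begin{equation}\label{sizes}
\ep_n(A)\ge\frac1{2\beta},\qquad
\ep_n(A_Y)\ge\frac{r^{1/n}}{2\beta^2},\qquad
\ep_1(A_V)\ge\frac{r^{1/2n}}{2\beta}.
\end{equation}

\medskip
{\em Step 2.} We claim that $\ep_{2n}(A_V)\le40$. Otherwise $mA_V$ generates
$l$-jets at a general point, where $l=40m$ and $m$ is large and divisible. The rank
of the jet bundle is $\rho=\binom{l+2n}{2n}$.

Let $X^\circ$ be the smooth locus. The sheaf $\Omega_X$ is semistable of degree $0$.
By the Mehta--Ramanathan theorem, so are the restrictions of all its symmetric
powers to one general complete intersection curve in $X^\circ$, cut out by members
of $|aA|$. Filtering by the order of vanishing along this curve, we obtain,
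uniformly in $j$,
\[
\begin{split}
\frac{h^0(X^\circ,S^j\Omega_X(2mA))}{\operatorname{rank}S^j\Omega_X}
&\le\sum_{0\le i\le2m/a}\binom{i+n-2}{n-2}\bigl((2m-ia)a^{n-1}A^n+1\bigr)\\
&=(1+o(1))(2m)^nA^n/n!.
\end{split}
\]
The diagonal $X\subset V$ has conormal bundle $\Omega_X$ over $X^\circ$, and
$A^n\le1$. So vanishing to order $2l$ along the diagonal imposes at most
$(1+o(1))(2l)^n(2m)^n/(n!)^2\le\rho/2$ conditions on sections of $mA_V$.

Choose $\rho$ eigensections for the Galois group of $V\to X\times X$ whose $l$-jets
have nonzero determinant. Since $K_V\sim_\Q0$, the divisor of this determinant
descends to an effective divisor $D\sim_\Q\rho m(A_1+A_2)$ on $X\times X$. After a
constant change of basis, at least half of the sections vanish to order $2l$ along
the diagonal. So $D$ has multiplicity at least $\rho l/2=20\rho m$ at $(x,x)$ for
very general $x$. On the other hand, expand a section of a multiple of $A_1+A_2$ in
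products of bases adapted to the order at $x$. This shows that the multiplicity is
at most $2\rho m\,\ep_1(A)\le2\rho m$, a contradiction.

\medskip
{\em Step 3.} Put $t_0=40$ and $t_{j+1}=(\beta t_j)^{6n}$. Then
$t_{2n}\le2^{(n+1)^{O(n)}}$. We assume that $r>(\beta t_{2n})^{10n^2}$ and derive a
contradiction. By (\ref{sizes}) we have $\ep_1(A_V)>t_{2n}$. So there are $j<2n$ and
$k$ with $\ep_{k+1}(A_V)\le t_j$ and $\ep_k(A_V)>t_{j+1}$. Lemma~\ref{jump} gives a
fibration of $V$ with $K_{\cF}\preceq\lambda A_V$ and $w=A_V^d\cdot W$, where
\begin{equation}\label{small}
\lambda<1,\qquad w\le t_{2n},\qquad\lambda w<\delta(2\beta)^{-n}.
\end{equation}
The foliation descends to $X\times X$, which is $\Q$-factorial because
$H^1(X,\cO_X)=0$. We denote it by $\cF$ on $X\times X$ and on $Y\times Y$ as well.

The general fibers of $p_i:V\to X$ are copies of $Y$. If $p_i|_W$ had fibers of
dimension $e>0$, then $w\ge\ep_n(A)^{d-e}\ep_n(A_Y)^e$, contrary to (\ref{sizes})
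and (\ref{small}). So both maps $\cF\to p_i^*T_X$ are injective, and $d\le n$.

An effective integral divisor $D\preceq\lambda A$ on $X$ does not pass through a
very general point, since $\lambda\ep_1(A)<1$. So the restriction of $K_{\cF}$ to a
very general $X\times\{x'\}$ has at most one section up to scalars. The Pl\"ucker
coordinates of $dp_2(\cF)\subset T_{x'}X$ are such sections. Hence this subspace
does not depend on the first coordinate. It defines a foliation $\cF_2$ of rank $d$
on $X$ with leaves $p_2(W)$. Restricting $\cF\to p_2^*\cF_2$ to $\{x\}\times X$, we
get $K_{\cF_2}\preceq\lambda A$. If $d<n$, then (\ref{fiber}) contradicts
(\ref{small}). Thus $d=n$.

\medskip
{\em Step 4.} Let $W_t$ be the normalization of the closure of a very general leaf
in $Y\times Y$, and $H\subset G$ its stabilizer. The divisor
$K_{\cF}|_{W_t}-K_{W_t}$ is $\Q$-linearly equivalent to an effective divisor
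\cite[\S3]{AD}. Let $R_i$ be the divisor of the pull-back of the volume form of $Y$
by $p_i:W_t\to Y$. It is effective and $H$-invariant, and
$R_i\cdot A_i^{n-1}\le\lambda|H|w$. If a component of $R_i$ dominated a divisor of
$X$ through a very general point, its $H$-orbit would contribute at least
$|H|\ep_n(A)^{n-1}$. This contradicts (\ref{small}). So the branch divisors of the
two projections $W_t\to Y$ lie in a fixed divisor of $Y$.

There are only finitely many covers of $Y$ of given degree with such branch
divisors. Hence there are a variety $J$ and generically finite rational maps
$f_1,f_2:J\dashrightarrow Y$ such that the leaf $W_t$ is the image of
$(f_1,f_2\circ g_t)$ with $g_t\in\operatorname{Bir}(J)$. This holds for a set of $t$
which is not contained in a countable union of proper subvarieties.

The variety $J$ is not uniruled. By \cite{Han}, we can choose it smooth and
projective, so that $\operatorname{Aut}^0(J)$ is an abelian variety of countable
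index in $\operatorname{Bir}(J)$. After changing $f_2$, we have
$g_t\in\operatorname{Aut}^0(J)$ for a dense set of $t$. These leaves are dense in
$Y\times Y$. So $\operatorname{Aut}^0(J)$ has a dense orbit, $J$ is an abelian
variety, and the pull-back of $\cF$ to $J\times J$ is the foliation by graphs of
translations.

At a general point $(y,y')$, the foliation $\cF$ is therefore the graph of
$(df_2)_{z'}\circ(df_1)_z^{-1}$, for any $z$ over $y$ and $z'$ over $y'$. It follows
that $(df_1)_z^{-1}:T_yY\to\operatorname{Lie}J$ depends only on $y$. So the
holomorphic $1$-forms of $J$ descend to rational $1$-forms on $Y$. These are regular
on a resolution of $Y$, because their pull-backs are regular. This contradicts
$H^1(Y,\cO_Y)=0$.
\end{proof}

\section{Proof of the theorem}

A {\em Calabi--Yau pair} is a projective LC pair $(X,B)$ with standard coefficients
and $K_X+B\equiv0$. Then $K_X+B\sim_\Q0$ by \cite{Kaw,CKP}. The {\em index} is the
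least $r>0$ such that $r(K_X+B)$ is principal. It is invariant under crepant
birational maps. The index one cover $(Y,B_Y)$ has $B_Y$ reduced and $K_Y+B_Y\sim0$,
and its Galois group $\mu_r$ acts faithfully on the log volume form. Conversely, the
quotient of such a pair by a finite group is a Calabi--Yau pair, whose index is the
order of the character on the log volume form. Let $I_n$ be the supremum of the
indices in dimension at most $n$, with $I_0=1$.

\begin{Thm}\label{index}
$I_n\le2^{(n+1)^{O(n)}}$.
\end{Thm}

We recall the decomposition theorem \cite{GGK,HP}. A canonical projective variety
$Y$ with $K_Y\sim0$ has a quasi-\'etale cover which is a product of an abelian
variety, irreducible Calabi--Yau varieties and irreducible symplectic varieties.
The last two kinds of factors have stable tangent sheaves and keep their kind under
quasi-\'etale covers. In dimension $e$, they have $h^i(\cO)=1$ for $i=0,e$,
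respectively for $i=0,2,\dots,e$, and $h^i(\cO)=0$ otherwise.

On any quasi-\'etale cover $Y'$ of this product, Stein factorization gives
contractions $Y'\to Z_i$ to varieties of the same kinds, with $Y'\to\prod Z_i$
quasi-\'etale. They correspond to the trivial part of $T_{Y'}$ and to its other
stable summands, which are pairwise non-isomorphic. So they are canonical up to
order. We call them the {\em factors}. We say that $Y$ is {\em indecomposable} if
there is only one factor and it is not abelian. In this case $T_Y$ is stable and
$H^1(Y,\cO_Y)=0$.

Let $K$ be the field of Laurent series in $t$ which are algebraic over $\C(t)$.
Let $(F,B_F)$ be a geometrically integral Calabi--Yau pair over $K$, and $\omega$ a
rational $b$-canonical form with divisor $-bB_F$. Its {\em weight} is
\[
w(\omega)=\min_E\frac{1+\frac1b\ord_E(\omega\otimes(dt/t)^b)}{\ord_Et},
\]
where $E$ runs over the components of the special fibers of all normal models.

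\begin{Lem}\label{weight}
If $\dim F\le f$ and $b$ is the index of $(F,B_F)$, then $b$ and the denominator of
$w(\omega)$ are at most $P_f=(2S_fI_f)^{O(f^2)}$.
\end{Lem}

\begin{proof}
Spread the pair out over a projective curve, and add to the boundary of a log
resolution the reduced special fiber and many general fibers. By (GM) we get a
$\Q$-factorial DLT model, whose boundary contains the reduced special fiber and
whose log canonical divisor is $\Q$-linearly trivial over the curve. Every component
of its special fiber computes $w(\omega)$.

Suppose that $(F,B_F)$ is not KLT. Take an LC place $S$ as in Lemma~\ref{stein}. We
may assume that it is a divisor on the DLT model. Adjunction shows that the residue
of $\omega$ on $S$ has the same weight, if we keep the normalization $\ord t=1$.
The residue is a constant times a power of a form of minimal degree on $(S,\Diff)$,
which is a Calabi--Yau pair over an extension of $K$ of degree at most $S_f$. So the
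denominator is at most $S_fI_fP_{f-1}$.

Suppose that the pair is KLT. The weight is invariant under finite covers. Taking a
$b$-th root of $\omega$, we may assume that $F$ is canonical, $B_F=0$ and $b=1$.
Then $\int_{F_t}|\omega|^2=|t|^{2w+o(1)}$, so the weight is additive for products.
The absolute Galois group $\hat\Z$ of $K$ is free. Hence a cover of the smooth locus
defined by an open characteristic subgroup of the geometric fundamental group
descends to $K$. So we may assume that $F$ has factors $Z_i$. They are defined over
an extension of degree at most $f!$. It now suffices to bound the denominator for a
single factor $Z$, of dimension $e\le f$.

If $Z$ is geometrically abelian, we use that $\exp(2\pi iw)$ is an eigenvalue of the
monodromy on $H^e(Z_t,\Q)$; see \cite[\S3]{FM}. This space has dimension at most
$4^e$, so the denominator is at most $2\cdot16^e$.

Otherwise let $\cZ$ be a DLT model as above, obtained from a resolution of $Z$
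without horizontal boundary. Let $\cZ'$ be its normalized base change by $t=s^l$,
with $l$ so divisible that the special fiber $\cZ'_0$ is reduced. The pair
$(\cZ',\cZ'_0)$ is LC, with log volume form $s^{-lw}\omega\wedge ds/s$. A generator
$g$ of $\mu_l$ multiplies this form by a root of unity $\zeta$, whose order is the
denominator of $w$.

The fiber $\cZ'_0$ is Du Bois, so $h^i(\cO_{\cZ'_0})=h^i(\cO_Z)$ \cite{KK}. If $e$
is odd, Serre duality shows that the alternating trace of $g$ on
$H^*(\cO_{\cZ'_0})$ is $1-\zeta^{-1}$. We may assume that it is nonzero. If $e$ is
even, the cohomology lies in even degrees and has total dimension at most $e$. So in
both cases some $g^j$ with $1\le j\le e$ has nonzero alternating trace. By the
Lefschetz formula \cite{BFQ}, $g^j$ has a fixed point on $\cZ'_0$.

At most $e+1$ components of $\cZ'_0$ pass through this point. Indeed this holds on
the DLT model $\cZ$. Moreover the components over a given component of $\cZ_0$ are
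disjoint, since they form the reduced part of a PLT boundary once the other
coefficients are slightly lowered. Hence some $g^{j'}$ with $1\le j'\le e(e+1)$
preserves a component. It acts on the residue there by $\zeta^{j'}$, whose order is
therefore at most $I_e$. The denominator is at most $e(e+1)I_e$.
\end{proof}

\begin{Cor}\label{base}
Let $(X,B)$ be a projective LC pair with standard coefficients, and $h:X\to Z$ a
contraction of relative dimension $f$ with $K_X+B\sim_\Q0$ over $Z$. Let $b$ be the
index of the generic fiber. Then
\[
b(K_X+B)\sim b\,h^*(K_Z+B_Z+M)
\]
for an LC g-pair $(Z,B_Z+M)$ of level $P_f$, with this $b$ in condition (b).
It is KLT if $(X,B)$ is KLT.
\end{Cor}

\begin{proof}
This is the canonical bundle formula \cite{Amb,FG}, with $M$ determined by a
$b$-canonical form $\omega$ on the generic fiber. We only have to check the level.
For a prime divisor $P$ on a model of $Z$, the number $1-b_P$ is the LC threshold of
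$h^*P$ over the generic point of $P$. Comparing coefficients in the formula, we find
that $m_P$ is the weight of $\omega$ over a general curve transversal to $P$.
So (a) follows from Lemma~\ref{weight}.

Let $P$ be a prime divisor on $Z$. Let $E\subset X$ dominate $P$, with multiplicity
$k$ in $h^*P$. If $E$ has coefficient $1$ in $B$, then $b_P=1$. If it has
coefficient $1-1/l$, then $1-b_P\le1/(kl)$, while $klb(b_P+m_P)$ is an integer.
This is (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
Let $(X,B)$ be a Calabi--Yau pair of dimension $n$ and index $r$, with index one
cover $(Y,B_Y)$.

{\em Case 1: the pair is not KLT.} Twist $(Y,B_Y)$ by the $\mu_r$-extension
$\C(t^{1/r})$ of $\C(t)$, and apply Lemma~\ref{stein}. We obtain an LC place of
$(Y,B_Y)$ whose $\mu_r$-orbit has at most $S_n$ elements. Its stabilizer acts
faithfully on the residue of the log volume form. So the order of the stabilizer is
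the index of $(E,\Diff)$, where $E$ is the corresponding divisor on a DLT model of
$(X,B)$. Hence $r\le S_nI_{n-1}$.

From now on the pair is KLT. Replacing $Y$ by an equivariant terminalization, we
assume that $Y$ is terminal and $X$ is $\Q$-factorial.

{\em Case 2: the index one cover of some birational contraction of $(X,B)$ is not
indecomposable.} Take a quasi-\'etale cover of it which has factors and is Galois
over the contracted pair. A generator of $\mu_r$ lifts to an automorphism $g$ of
finite order, and $g^{n!}$ acts on each factor. Its eigenvalue on the volume form has
order at most $2\cdot16^n$ on the abelian factor, and at most $I_{n-1}$ on the
others. Hence $r\le2\cdot16^n\,n!\,I_{n-1}^n$.

Assume that we are not in Case 2. Choose an effective divisor $D$ on $X$ of minimal
positive Iitaka dimension $d$, taking $D$ ample if $d=n$. By (GM) for
$(X,B+\eta D)$ with $\eta$ small, there are a birational contraction
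$X\dashrightarrow X'$ and a contraction $X'\to Z$ with $\dim Z=d$. If $d=n$, then
$Z=X$. Corollary~\ref{base} gives a KLT g-pair of level $P_{n-d}$ with numerically
trivial log canonical divisor on a small $\Q$-factorialization $Z_1$ of $Z$. Every
prime divisor of $Z_1$ is dominated by a prime divisor of $X$. So pulling divisors
back from $Z_1$ to $X$ preserves the Iitaka dimension. Therefore every divisor of
positive Iitaka dimension on $Z_1$ is big.

{\em Case 3: $K_{Z_1}$ is not pseudo-effective.} A $K_{Z_1}$-MMP ends with a Mori
fiber space, and its base must be a point. Corollary~\ref{CY}(3) gives
$r\le(2P_{n-d})^{(d+1)^{O(d)}}$.

{\em Case 4: $K_{Z_1}$ is pseudo-effective.} Then $B_Z=0$ and $K_{Z_1}\equiv0$, so
$K_{Z_1}\sim_\Q0$. Suppose that $d<n$. Let $E$ be the sum of the prime divisors on
$X'$ whose images in $Z$ have codimension at least $2$. It has Iitaka dimension $0$,
so a good minimal model $X''$ of $(X',B_{X'}+\eta E)$ contracts it. Let $Y''$ be the
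index one cover of the resulting Calabi--Yau pair. A pluricanonical form of $Z$
pulls back to a tensor on $Y''$ which is regular in codimension $1$. So the
saturated conormal sheaf of $Y''\dashrightarrow Z$ has nonnegative degree, and
$T_{Y''}$ is not stable. This is Case 2, which we have excluded. Hence $d=n$ and
$B=0$, and Proposition~\ref{prim} bounds $r$.

Put $a_n=\log_2I_n$. The four cases and Lemma~\ref{weight} show that
\[
a_n\le\max_{1\le d\le n}(n+1)^{C_1d}\bigl(a_{n-d}+(n+1)^{C_1(n-d)}\bigr)
\]
for an absolute constant $C_1$. By induction, $a_n\le(n+1)^{(C_1+1)n}$.
\end{proof}

Theorem~\ref{main} is the case $D=0$ of the following logarithmic version.

\begin{Thm}\label{log}
Let $D$ be a reduced simple normal crossing divisor on a smooth projective $n$-fold
$X$, with $K_X+D$ pseudo-effective. Suppose that $\dim H^0(X,m(K_X+D)+A)$ is a
bounded function of $m>0$ for every ample divisor $A$. Then
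$H^0(X,m(K_X+D))\ne0$ for some $1\le m\le2^{(n+1)^{Cn}}$.
\end{Thm}

\begin{proof}
A good minimal model $(X',D')$ of $(X,D)$ has Iitaka dimension $0$, so it is a
Calabi--Yau pair. Let $m$ be its index. Then
$H^0(X,m(K_X+D))=H^0(X',m(K_{X'}+D'))\ne0$, and we apply Theorem~\ref{index}.
\end{proof}

\section{Addendum}

The estimates above also give a bound of the same order for every numerical
Kodaira dimension.

\begin{Thm}
Let $(X,B)$ be a projective LC pair of dimension $n$ with standard coefficients,
such that $K_X+B$ is pseudo-effective. Then there is an integer
$1\le m\le2^{(n+1)^{O(n)}}$ such that $|\lfloor m(K_X+B)\rfloor|$ is nonempty and
defines the Iitaka fibration of $K_X+B$.
\end{Thm}

\begin{proof}
By (GM) we may assume that $K_X+B$ is the pull-back of an ample divisor by a
contraction $h:X\to Z$. If $Z$ is a point, we apply Theorem~\ref{index}.
Otherwise Corollary~\ref{base} and Theorem~\ref{index} give an LC g-pair
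$(Z,B_Z+M)$ of level $p\le2^{(n+1)^{O(n)}}$ with $N=K_Z+B_Z+M$ ample.
By Theorem~\ref{gap}(3), $|\lfloor mN\rfloor|$ is birational for some multiple $m$
of $b$ with $m\le(2p)^{(n+1)^{C_0n}}$. Since $b$ divides $m$, its sections pull back
to sections of $\lfloor m(K_X+B)\rfloor$.
\end{proof}

\end{document}
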